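\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vrad}{\operatorname{vrad}}

\begin{document}
\title{The Symplectic Outer Radius of a Convex Body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every convex body in $\R^{2n}$ can be mapped by a symplectomorphism into a ball
whose radius is at most a universal constant times the volume radius of the body. Consequently,
Viterbo's volume--capacity inequality holds, up to a dimension-independent constant, for all
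generalized symplectic capacities, including the higher Ekeland--Hofer capacities and the
Lagrangian capacity. For arbitrary compact sets we prove a similar bound in terms of covering numbers.
\end{abstract}

\section{Introduction and Results} \label{sec:intro}

A basic way to measure a subset of the phase space is to ask for the smallest ball into which it
can be moved by a symplectomorphism. Volume gives one obstruction. Since the work of
Gromov~\cite{G} and of Ekeland and Hofer~\cite{EH1,EH2} it has been known that there are many
others, and the exact answer is known for very few sets (see~\cite{CHLS,Schle}). In this paper we
answer the question for all convex bodies, up to a factor which depends neither on the body nor on
the dimension.

We identify $\R^{2n}$ with $\C^n$ through $z=q+ip$, and use the symplectic form
$\omega=\sum dq_j\wedge dp_j$. The closed Euclidean ball of radius $r$ about the origin of $\R^d$
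is $B^d(r)$, and $B^d=B^d(1)$. For compact sets $U,V\subset\R^{2n}$ we write $U\preceq V$ if some
symplectomorphism of $\R^{2n}$ maps $U$ into $V$. This relation is transitive and compatible with
Cartesian products. Following~\cite{CHLS}, a {\it generalized capacity} is a non-negative function
$c$ on compact sets such that $c(U)\le c(V)$ whenever $U\preceq V$, and $c(tU)=t^2c(U)$ for $t>0$.
We always assume that $0<c(B^{2n})<\infty$. Among those with $c(B^{2n})=\pi$, the largest is
$$ c^B(U)=\inf\{\pi R^2 \, : \, U\preceq B^{2n}(R)\}. $$
We call $\sqrt{c^B(U)/\pi}$ the {\it symplectic outer radius} of $U$. A convex body is a compact
convex set with non-empty interior, not necessarily symmetric. Its volume radius is
$$\vrad(K)=\bigl(\Vol(K)/\Vol(B^{2n})\bigr)^{1/2n}.$$
The letters $C,C_0,C_1$ stand for positive universal constants, and the value of $C$ may change
from line to line. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

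Viterbo~\cite{V} conjectured that $c(K)\le\pi\vrad^2(K)$ for every convex body $K$ and every
capacity which equals $\pi$ both on the unit ball and on the cylinder $B^2\times\C^{n-1}$. He proved
this up to a factor of order $n$. The sharp inequality was disproved by Haim-Kislev and
Ostrover~\cite{HKO}. Up to a universal constant it is true, by the following theorem of
Artstein-Avidan, Milman and Ostrover~\cite{AMO}.

\begin{theorem}[\cite{AMO}] \label{thm:AMO}
Every convex body $K\subset\R^{2n}$ is mapped by an affine symplectic map into the cylinder
$B^2(C\vrad(K))\times\C^{n-1}$.
\end{theorem}

Theorem~\ref{thm:AMO} confines two of the $2n$ coordinates. Our main result confines all of them.

\begin{theorem} \label{thm:main}
There is a universal constant $C_0$ such that for every $n$ and every convex body
$K\subset\R^{2n}$,
$$ \pi\vrad^2(K)\ \le\ c^B(K)\ \le\ C_0\,\pi\vrad^2(K). $$
\end{theorem}

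Thus, up to a universal dilation, volume is the only obstruction to embedding a convex body
symplectically into a ball. With a constant depending on $n$, this follows from John's theorem and
Guth's theorem on polydiscs~\cite{Gu}. However, an argument which starts by enclosing $K$ in an
ellipsoid loses a factor of order $n$ in general. Indeed, the ellipsoid of least volume containing
the cross-polytope ${\rm Conv}\{\pm e_j\}$ is the unit ball, while the volume radius of the
cross-polytope is of order $n^{-1/2}$. The same example shows that, unlike Theorem~\ref{thm:AMO},
Theorem~\ref{thm:main} is false for affine symplectic maps.

The difference between the two theorems is seen by the capacities which distinguish the ball from
the cylinder. The $k$-th Ekeland--Hofer capacity $c_k^{\rm EH}$ equals $\lceil k/n\rceil\pi$ on the
unit ball and $k\pi$ on the unit cylinder~\cite{EH2}. The Lagrangian capacity $c_L(U)$ is the
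supremum, over Lagrangian tori in $U$, of the infimum of the positive symplectic areas of discs in
$\R^{2n}$ with boundary on the torus. By a theorem of Cieliebak and Mohnke~\cite{CM}, it equals
$\pi/n$ on the ball and $\pi$ on the cylinder.

\begin{corollary} \label{cor:Viterbo}
For every generalized capacity $c$ and every convex body $K\subset\R^{2n}$,
$$ \frac{c(K)}{c(B^{2n})}\le C_0\left(\frac{\Vol(K)}{\Vol(B^{2n})}\right)^{1/n}. $$
In particular, $c_k^{\rm EH}(K)\lesssim (k+n)\Vol(K)^{1/n}$ for all $k\ge1$, and
$c_L(K)\lesssim\Vol(K)^{1/n}$.
\end{corollary}

The ball shows that these bounds have the optimal order. The ones which follow from
Theorem~\ref{thm:AMO} are weaker by factors of order $\min\{k,n\}$ and $n$, respectively.

Our starting point was the work of Gluskin and Ostrover~\cite{GO2} on the Ekeland--Hofer--Zehnder
capacity of a random rotation $OK$ of a symmetric convex body. They compare its expectation with two
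Euclidean quantities, the squared inradius $r^2(K)$ and the squared volume radius
(see Table~1 in~\cite{GO2}). Theorem~\ref{thm:main} identifies the second one, up to a constant, with the
symplectic invariant $c^B(OK)$, for every rotation $O$. For the cube $[-1,1]^{2n}$, for example, the
expected Ekeland--Hofer--Zehnder capacity is of order $\sqrt{n/\ln n}$, whereas $c^B$ is of order $n$
in every orientation. If a body also contains a symplectic ball of comparable volume radius, all of
its generalized capacities are determined up to a constant.

\begin{corollary} \label{cor:balls}
Let $c$ be any generalized capacity.
\begin{enumerate}
\item If $K$ is the unit ball of $\ell_p^{2n}$ with $1\le p\le2$, then
$c(OK)\asymp n^{1-2/p}\,c(B^{2n})$ for every $O\in{\rm O}(2n)$.
\item If $n\ge2$ and $T\subset\R^n$ is a centrally symmetric convex body with polar body $T^\circ$, then the
Lagrangian product $T\times T^\circ\subset\R^n_q\times\R^n_p$ satisfies
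$c(T\times T^\circ)\asymp c(B^{2n})$.
\end{enumerate}
\end{corollary}

Only the upper bounds here are new. The lower bound in the second part comes from the recent
preprint~\cite{OAI}, which is used nowhere else in this paper.

Without convexity, volume gives no upper bound on the symplectic size, even for star-shaped
domains~\cite{Her}. Metric entropy does. Let $N(U,V)$ be the least number of translates of $V$
needed to cover $U$.

\begin{theorem} \label{thm:entropy}
Let $n\ge3$, let $U\subset\R^{2n}$ be a non-empty compact set, and put $N=N(U,B^{2n})$. Then
$$U\preceq B^{2n}\bigl(CN^{C/n}\bigr).$$
In particular, any union of at most $e^n$ unit balls can be mapped by a symplectomorphism into a ball of
universally bounded radius.
\end{theorem}

For related results on non-convex sets, see Viterbo's bound on the displacement energy of a
Lagrangian submanifold by its volume~\cite{V}, and the squeezing of certain sets of vanishing
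$n$-dimensional Hausdorff measure in~\cite{GZ}.

Theorem~\ref{thm:entropy} does not directly imply Theorem~\ref{thm:main}. A convex body is covered
efficiently by an ellipsoid of comparable volume, but this ellipsoid may be symplectically very far from
a ball. The main ingredient of Theorem~\ref{thm:main} is the next statement, which allows any
ellipsoid and assumes a covering estimate at every scale. All ellipsoids in this paper are closed and
centered at the origin.

\begin{theorem} \label{thm:ellipsoid}
Let $U\subset\R^{2n}$ be compact, and let $\cE$ be an ellipsoid such that
\begin{equation} \label{eq:regular}
N(U,t\cE)\le e^{n/t}\quad\text{for all } t\ge1.
\end{equation}
Then $U\preceq\cE'$ for some ellipsoid $\cE'$ with $\Vol(\cE')\le C^n\Vol(\cE)$.
\end{theorem}

\noindent{\bf A Quick Proof Overview:}
Suppose that our set is a product $E\times Y$, where $E$ is an ellipsoid and $Y$ is covered by
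exponentially many translates of another ellipsoid. We want to move all these translates to the
origin, and use the factor $E$ to keep them apart. A bounded nonlinear shear first records the
approximate position of a point of $Y$ in the action coordinates of $E$ (Lemma~\ref{lem:record}).
We then translate the point back by a function of these action coordinates. To be symplectic, this
translation must be accompanied by a change of the conjugate coordinates, which may be huge. These
coordinates are angles, so the change is harmless. The result is a product of two ellipsoids
(Proposition~\ref{prop:compress}).

To prove Theorem~\ref{thm:ellipsoid} we split the coordinates into blocks of doubling dimension,
and use each compressed block as the factor $E$ for the next one. There are about $\log n$ steps,
and their losses do not accumulate, since the shear disturbs $Y$ only along a subspace of small
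dimension. Pisier's regular $M$-ellipsoid supplies the hypothesis~\eqref{eq:regular} for a convex
body, and an explicit wrapping takes the final ellipsoid into a ball. The tools are collected in
Section~\ref{sec:prelim}, and the proofs are given in Section~\ref{sec:proofs}.

\begin{remarks} {\rm
(i) The constant $C_0$ is at least $e$. Indeed, the product $P$ of $n$ discs of area one has
$c^B(P)=n$ by~\cite{EH2}, while $\pi\vrad^2(P)=(n!)^{1/n}$. We have not tried to optimize constants.

(ii) Several ideas in the proof are borrowed. The use of an $M$-ellipsoid together with Williamson's
normal form comes from~\cite{AMO}. Passing from ellipsoids to prisms and wrapping the angle variables
goes back to Traynor~\cite{Tr} (see also~\cite{Schle}). Separating overlapping sheets by means of an
additional factor is the principle behind symplectic folding~\cite{Schle} and Guth's
embeddings~\cite{Gu}.

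(iii) Our results concern embeddings {\it into} balls. We do not address the question, discussed
in~\cite{GO1}, of whether the Gromov width of a convex body is equivalent to its cylindrical capacity.
}
\end{remarks}

\section{Preliminaries} \label{sec:prelim}

This section contains the known results that we need, and two auxiliary constructions.

\subsection{Ellipsoids, prisms, and action--angle coordinates} \label{sec:prisms}

For $a\in(0,\infty)^n$ set
$$ E(a)=\Bigl\{z\in\C^n : \sum_j\frac{\pi|z_j|^2}{a_j}\le1\Bigr\},\qquad
\Delta(a)=\Bigl\{I\in(0,\infty)^n : \sum_j\frac{I_j}{a_j}<1\Bigr\}, $$
and $\Pi(a)=a_1\cdots a_n$. Then $tE(a)=E(t^2a)$ and $\Vol(E(a))=\Pi(a)/n!$. By Williamson's theorem
(see~\cite[Section~1.7]{HZ}), every ellipsoid in $\R^{2n}$ is a linear symplectic image of some
$E(a)$ with $a_1\le\dots\le a_n$.

Let $\T^n=\R^n/\Z^n$. On $\R^n\times\R^n$ and $\R^n\times\T^n$ we use coordinates $(I,\theta)$ and the
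form $\sum dI_j\wedge d\theta_j$. The formula $z_j=\sqrt{I_j/\pi}\,e^{2\pi i\theta_j}$ defines a
symplectic embedding
\begin{equation} \label{eq:action-angle}
\Delta(a)\times\T^n\hookrightarrow E(a).
\end{equation}
Conversely, for every $\varepsilon>0$, any disc about $0\in\C$ has a symplectic embedding
$z\mapsto(I,\theta)$ into $(0,\infty)\times(0,1)$ with $I\le\pi|z|^2+\varepsilon$
(see~\cite{Tr} and~\cite[Section~3.1]{Schle}). A product of such maps, with $\varepsilon$ small, is a
symplectic embedding
\begin{equation} \label{eq:Traynor}
V(a):={\rm Int}\,E(\tfrac32a)\hookrightarrow\Delta(2a)\times(0,1)^n .
\end{equation}
Note that $V(a)$ is a convex open neighbourhood of $E(a)$.

To pass from embeddings to global maps we use the extension after restriction principle
(see~\cite{EH1} and~\cite[Appendix~A]{Schle}).

\begin{theorem}[{\bf Ekeland--Hofer}] \label{thm:extension}
Let $V\subset\R^{2n}$ be open and convex, let $\varphi:V\to\R^{2n}$ be a symplectic embedding, and let
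$X\subset V$ be compact. Then some symplectomorphism of $\R^{2n}$ agrees with $\varphi$ on $X$.
\end{theorem}

\subsection{Wrapping an ellipsoid into a ball}

The following is the case of ellipsoids in Theorem~\ref{thm:main}. A bound of this kind can also be
derived from four-dimensional embeddings and the suspension construction of Buse and Hind~\cite{BH}.
We give a direct proof.

\begin{proposition} \label{prop:wrap}
For every $a\in(0,\infty)^n$ one has $E(a)\preceq E(\rho,\dots,\rho)$, where $\rho=8\,\Pi(a)^{1/n}$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:wrap}}]
By scaling we may assume that $\Pi(a)=4^{-n}$, so that $\rho=2$. Choose integers $e_j$ with
$2a_j\le2^{e_j}<4a_j$. Then $\sum e_j\le0$. Composing~\eqref{eq:Traynor} with
$(I_j,\theta_j)\mapsto(2^{-e_j}I_j,2^{e_j}\theta_j)$, we embed $V(a)$ into
$\Delta(1,\dots,1)\times Q$, where $Q=\prod_j(0,2^{e_j})$.

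Order the coordinates so that $e_j\le0$ exactly for $j\le r$. Put $s_j=-(e_1+\dots+e_j)$ for
$0\le j\le r$, and $t_k=e_{r+1}+\dots+e_{k-1}$ for $k>r$. Define a linear map $T$ of $\R^n$ by
$$ (Tx)_j=x_j+\sum_{k>r,\ t_k<s_j}2^{t_k-s_j}x_k\quad(j\le r),\qquad (Tx)_k=x_k\quad(k>r). $$
Its matrix is triangular, with unit diagonal and non-negative entries. Its row sums are at most $2$,
because the $t_k$ are distinct integers. Hence
$$(I,\theta)\mapsto(T^{\top}I,\ T^{-1}\theta \bmod \Z^n)$$
is a symplectic map of $\Delta(1,\dots,1)\times Q$ into $\Delta(2,\dots,2)\times\T^n$.
By~\eqref{eq:action-angle} and Theorem~\ref{thm:extension}, it remains to show that this map is
injective. For this it suffices to prove that $x=0$ whenever $x\in\Z^n$ and $|(Tx)_j|<2^{e_j}$ for all $j$.

Given such an $x$, let $X=\sum_{k>r}2^{t_k}x_k$. Since $|x_k|\le2^{e_k}-1$ for $k>r$, we have
$|X|<2^{e_{r+1}+\dots+e_n}\le2^{s_r}$. For $j\le r$ one has $(Tx)_j\equiv2^{-s_j}X \pmod 1$. If
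$2^{s_{j-1}}$ divides $X$, then $(Tx)_j\in2^{e_j}\Z$. This forces $(Tx)_j=0$, and so $2^{s_j}$ divides
$X$. By induction, starting from $s_0=0$, we find that $(Tx)_j=0$ for all $j\le r$, and that $X=0$.
If $k>r$ were the first index beyond $r$ with $x_k\ne0$, the equation $X=0$ would make $x_k$
divisible by $2^{e_k}$, which is impossible. Thus $Tx=0$, and $x=0$.
\end{proof}

\subsection{Regular $M$-ellipsoids}

We use the following form of Pisier's refinement of Milman's theorem
(see~\cite[Corollary~7.16]{Pi}).

\begin{theorem}[{\bf Pisier}] \label{thm:Pisier}
There is a universal constant $\kappa\ge1$ such that every centrally symmetric convex body
$K\subset\R^d$ admits an ellipsoid $\cE$ with
$$ \max\{N(K,t\cE),\,N(\cE,tK)\}\le e^{\kappa d/t}\quad\text{for all } t\ge1. $$
\end{theorem}

\subsection{A bounded encoding of a set of small entropy}

The next lemma encodes the approximate position of a point, in a set of possibly huge diameter, by a
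bounded Lipschitz map. The map consists of random Fourier features, as used by Rahimi and
Recht~\cite{RR}; periodic encodings for a similar purpose appear in the work of Boufounos~\cite{Bo}. We
write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_1$ for the $\ell_1$-norm.

\begin{lemma} \label{lem:encode}
Let $m,d\ge1$ be integers with $d\le30m$, and let $A\subset\R^d$ satisfy $N(A,B^d)\le N$, where $N\ge1$. Put
$M=3\cdot10^4N^{2/m}$. Then there are smooth maps $\tau:\R^d\to[0,\infty)^{2m}$ and
$\gamma_0:\R^{2m}\to\R^d$, and a subspace $G\subset\R^d$ with $\dim G\le m$, such that:
\begin{enumerate}
\item $\|\tau(x)\|_1\le M/4$ and $\|\tau(x)-\tau(x')\|_1\le|x-x'|$ for all $x,x'\in\R^d$.
\item $\nabla\tau_j(x)\in G$ for all $j$ and $x$.
\item If $x\in A$ and $\|y-\tau(x)\|_1\le1$, then $|x-\gamma_0(y)|\le M$.
\end{enumerate}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:encode}}]
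Set $\lambda=N^{2/m}$, $\delta=1/(100\lambda)$ and $R=2\cdot10^4\lambda$. Let ${\mathcal N}$ be the set of
centers of at most $N$ unit balls covering $A$, and let $g_1,\dots,g_m$ be independent standard
gaussian vectors in $\R^d$. The expected operator norm of the matrix with rows $g_j$ is at most
$\sqrt m+\sqrt d\le7\sqrt m$ (see~\cite[Theorem~II.13]{DS}). So, with probability at least $1/2$,
\begin{equation} \label{eq:upper}
\sum_{j=1}^m|\langle g_j,u\rangle|\le14m|u|\quad\text{for all } u\in\R^d.
\end{equation}
Fix $u$ with $|u|\ge R$, and let $\xi_j\in(-\pi,\pi]$ be congruent to $\langle g_j,u\rangle/R$ modulo
$2\pi$. The $\xi_j$ are independent. Their common density is the periodization of a gaussian density of
variance at least one, and so is bounded by $(2\pi)^{-1/2}+(2\pi)^{-1}<1$. Since
$|e^{i\xi_j}-1|\ge2|\xi_j|/\pi$, the probability that the inequality
\begin{equation} \label{eq:lower}
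\sum_{j=1}^m\bigl|e^{i\langle g_j,u\rangle/R}-1\bigr|\ge\delta m
\end{equation}
fails is at most the volume of the $\ell_1^m$-ball of radius $\pi\delta m/2$. This volume is
$(\pi\delta m)^m/m!\le(\pi e\delta)^m\le1/(10N^2)$. We can therefore fix $g_1,\dots,g_m$ so
that~\eqref{eq:upper} holds, and~\eqref{eq:lower} holds for all $u\in{\mathcal N}-{\mathcal N}$ with
$|u|\ge R$. Let $G$ be the span of the $g_j$, and define
$$ \tau(x)=\frac{1000\lambda}{m}\Bigl(1+\cos\frac{\langle g_j,x\rangle}{R},\
1+\sin\frac{\langle g_j,x\rangle}{R}\Bigr)_{j=1}^m . $$
Then $\|\tau\|_1\le4000\lambda\le M/4$. By~\eqref{eq:upper}, the Lipschitz constant of $\tau$ is at most
$1000\lambda\cdot14\sqrt2/R<1$. This gives the first two properties.

Suppose that $x,x'\in A$ and $|x-x'|>M$. Since $M\ge R+2$, the vector $x-x'$ is within distance $2$ of some
$u\in{\mathcal N}-{\mathcal N}$ with $|u|\ge R$. From~\eqref{eq:upper} and~\eqref{eq:lower} we get
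\begin{equation} \label{eq:separation}
\|\tau(x)-\tau(x')\|_1\ge\frac{1000\lambda}{m}\Bigl(\delta m-\frac{28m}{R}\Bigr)>4 .
\end{equation}
Take a smooth, locally finite partition of unity $\{\chi_\alpha\}$ on $\R^{2m}$, with $\chi_\alpha$
supported in the $\ell_1$-ball of radius one about a point $y_\alpha$. Choose $x_\alpha\in A$ with
$\|\tau(x_\alpha)-y_\alpha\|_1\le2$ if there is such a point, and let $x_\alpha=0$ otherwise. Put
$\gamma_0=\sum\chi_\alpha x_\alpha$. Let $x\in A$ and $\|y-\tau(x)\|_1\le1$. If $\chi_\alpha(y)>0$, then
$\|\tau(x)-y_\alpha\|_1\le2$. Hence $x_\alpha\in A$ and $\|\tau(x)-\tau(x_\alpha)\|_1\le4$, so that
$|x-x_\alpha|\le M$ by~\eqref{eq:separation}. As $\gamma_0(y)$ is a convex combination of such points
$x_\alpha$, the third property follows.
\end{proof}

\section{Proof of the Main Results} \label{sec:proofs}

We first turn the encoding of Lemma~\ref{lem:encode} into a symplectic map. Below,
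$\R^{2d}=\R^d_q\times\R^d_p$, and $\cA^\circ$ denotes the polar of an ellipsoid $\cA\subset\R^d$.

\begin{lemma} \label{lem:record}
Let $d\le30m$, let $\cA\subset\R^d$ be an ellipsoid, and let $A\subset\R^d$ be a compact set with
$N(A,\cA)\le N$, where $N\ge1$. Let $h\in(0,\rho]^{2m}$, and put $M=3\cdot10^4N^{2/m}$. Then there are a subspace
$G\subset\R^d$ with $\dim G\le m$, a smooth map $\gamma:\R^{2m}\to\R^d$, and a symplectic embedding
$$ \Phi:V(h)\times\R^{2d}\to\Delta(Mh)\times\T^{2m}\times\R^{2d},\qquad
\Phi(z,q,p)=(I,\theta,q,p'), $$
such that $p'-p\in2\rho(\cA^\circ\cap G)$ everywhere, and $q-\gamma(I)\in M\cA$ whenever $q\in A$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:record}}]
The statement is invariant under a linear change of $q$ accompanied by the dual change of $p$. We may
thus assume that $\cA=\cA^\circ=B^d$. Take $\tau,\gamma_0$ and $G$ from Lemma~\ref{lem:encode}.
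By~\eqref{eq:Traynor}, we map $z$ to a point $(I^0,\theta)\in\Delta(2h)\times(0,1)^{2m}$. We then
keep $\theta$ and $q$ fixed, and set
$$ I_j=I^0_j+2h_j\tau_j(q),\qquad p'=p-\sum_j2h_j\theta_j\nabla\tau_j(q). $$
This shear is a diffeomorphism. It adds $\sum2h_j\,d\tau_j\wedge d\theta_j$ to
$\sum dI^0_j\wedge d\theta_j$ and subtracts the same form from $\sum dq_k\wedge dp_k$, so it is symplectic.

The vector $y=(I_j/2h_j)_j$ has positive entries and satisfies $\|y-\tau(q)\|_1<1$. Hence
$\sum I_j/h_j<2+M/2\le M$, that is, $I\in\Delta(Mh)$. With $\gamma(I)=\gamma_0(y)$, we also have
$|q-\gamma(I)|\le M$ for $q\in A$. Next, $p'-p\in G$, and for every $u\in\R^d$,
$$|\langle p'-p,u\rangle|\le2\rho\,\|D\tau(q)u\|_1\le2\rho|u|.$$
Finally, we regard $(0,1)^{2m}$ as an open subset of $\T^{2m}$.
\end{proof}

Once $\theta$ is periodic, the action coordinates can steer the point $(q,p)$ freely. For any smooth
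function $S(I,q)$ and any smooth map $\gamma(I)$, the formulas
\begin{align}
(I,\theta,q,p)&\mapsto\bigl(I,\ \theta-\partial_IS,\ q,\ p-\partial_qS\bigr), \label{eq:steer-p}\\
(I,\theta,q,p)&\mapsto\bigl(I,\ \theta+D\gamma(I)^{\top}p,\ q-\gamma(I),\ p\bigr) \label{eq:steer-q}
\end{align}
define symplectomorphisms of $\Delta(Mh)\times\T^{2m}\times\R^{2d}$. Indeed, viewing $(I,q)$ as base
coordinates, the first is a fiberwise translation by an exact form, and the second is the cotangent
lift of $(I,q)\mapsto(I,q-\gamma(I))$. Both commute with integer translations of $\theta$. No bound on
$\partial_IS$ or $D\gamma$ is needed.

Composing $\Phi$ with~\eqref{eq:steer-q} and~\eqref{eq:action-angle} gives a symplectic embedding of
the convex open set $V(h)\times\R^{2d}$ into $\R^{4m}\times\R^{2d}$. Theorem~\ref{thm:extension}
now yields the following.

\begin{corollary} \label{cor:half}
In the setting of Lemma~\ref{lem:record}, for every compact set $A'\subset\R^d_p$,
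$$ E(h)\times A\times A'\ \preceq\ E(Mh)\times M\cA\times\bigl(A'+2\rho(\cA^\circ\cap G)\bigr). $$
\end{corollary}

Applying this once to $q$ and once to $p$ gives our inductive step. It is essential that $\Lambda$
does not appear in the second inequality of~\eqref{eq:compress} below.

\begin{proposition} \label{prop:compress}
There is a universal constant $C_1\ge1$ with the following property. Let $2m<d\le30m$ and
$b\in(0,\infty)^d$, and let $Y\subset\R^{2d}$ be a compact set with $N(Y,E(b))\le e^m$. Let
$h\in(0,\infty)^{4m}$ satisfy $\max h\le\Lambda\min b$, where $\Lambda\ge1$. Then
$$ E(h)\times Y\preceq E(C_1h)\times E(f) $$
for some $f=(f_1\le\dots\le f_d)$ with
\begin{equation} \label{eq:compress}
\Pi(f)\le(C_1\Lambda)^d\,\Pi(b)\qquad\text{and}\qquad f_{d-2m}\le C_1\max b .
\end{equation}
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:compress}}]
Put $M=3\cdot10^4e^2$, $\rho=\max h$ and $s=2\pi\Lambda$. The projections of $E(b)$ to $\R^d_q$ and
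$\R^d_p$ both equal $\cA=\{x:\sum\pi x_j^2/b_j\le1\}$. Since $\cA^\circ\subset(\pi/\min b)\cA$, we have
\begin{equation} \label{eq:polar}
2\rho\,\cA^\circ\subset s\cA .
\end{equation}
For a subspace $G\subset\R^d$, let $\cA_G$ be the image of $\cA$ under the linear map which multiplies by $s$ on
$G$ and is the identity on the $\cA$-orthogonal complement of $G$. It contains both $\cA$ and
$s(\cA\cap G)$.

We have $Y\subset A\times A'$, where the projections $A$ and $A'$ of $Y$ are each covered by at most
$e^m$ translates of $\cA$. Split $h=(h',h'')$ into two halves, so that
$E(h)\subset E(h')\times E(h'')$. By Corollary~\ref{cor:half} and~\eqref{eq:polar}, there is a subspace
$G_1$ with $\dim G_1\le m$ such that
$$ E(h')\times A\times A'\preceq E(Mh')\times M\cA\times A'',\qquad A''=A'+s(\cA\cap G_1). $$
The set $A''$ is covered by at most $e^m$ translates of the ellipsoid $2\cA_{G_1}$, whose polar is
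contained in $\cA^\circ$. The symplectic map $(q,p)\mapsto(p,-q)$ takes $M\cA\times A''$ to
$A''\times M\cA$. A second application of Corollary~\ref{cor:half} gives a subspace $G_2$ with
$\dim G_2\le m$ such that
$$ E(h'')\times A''\times M\cA\preceq E(Mh'')\times2M\cA_{G_1}\times\bigl(M\cA+s(\cA\cap G_2)\bigr). $$
The last factor lies in $2M\cA_{G_2}$. Let $G=G_1\times G_2$, let $G^\perp$ be its
$E(b)$-orthogonal complement, and let $L$ be the linear map equal to $s\cdot{\rm Id}$ on $G$ and to the
identity on $G^\perp$. Then $\cA_{G_1}\times\cA_{G_2}=L(\cA\times\cA)\subset\sqrt2\,L(E(b))$.
Moreover, $E(Mh')\times E(Mh'')\subset E(2Mh)$. Altogether,
$$ E(h)\times Y\preceq E(2Mh)\times{\mathcal F},\qquad\text{where } {\mathcal F}=3M\,L(E(b)). $$
Let $E(f)$, with $f_1\le\dots\le f_d$, be the Williamson normal form of ${\mathcal F}$. Comparing volumes,
and using $\dim G\le2m\le d$, we get $\Pi(f)\le(9M^2s)^d\,\Pi(b)$.

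It remains to bound $f_{d-2m}$. Let $\|\cdot\|$ and $\|\cdot\|_{\mathcal F}$ be the norms with unit balls
$E(b)$ and ${\mathcal F}$. On $G^\perp$ one has $\|x\|=3M\|x\|_{\mathcal F}$. In the Williamson
coordinates of ${\mathcal F}$, let $J$ be multiplication by $i$, and let $W$ be the span of the last
$2m+1$ complex axes. The map $J$ preserves $\|\cdot\|_{\mathcal F}$. Since $\dim_\R W=4m+2>2\dim G$,
there is a non-zero $x\in W$ with $x\in G^\perp$ and $Jx\in G^\perp$. For this vector,
$$ \frac{f_{d-2m}}{\pi}\|x\|_{\mathcal F}^2\le\omega(x,Jx)\le\frac{\max b}{\pi}\,\|x\|\,\|Jx\|
=\frac{9M^2\max b}{\pi}\,\|x\|_{\mathcal F}^2 . $$
The proposition follows with $C_1=18\pi M^2$.
\end{proof}

With these preparations we can prove the results of Section~\ref{sec:intro}.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:ellipsoid}}]
By Williamson's theorem we may assume that $\cE=E(a)$ with $a_1\le\dots\le a_n$. Since $e^{1/2}<2$,
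taking $t=2n$ in~\eqref{eq:regular} shows that $U$ lies in a single translate of $2n\cE$. This proves the
theorem for $n<30$, so let $n\ge30$.

Let $\ell\ge1$ be the largest integer with $10(2^{\ell+1}-1)\le n$. Divide the complex coordinates,
in their given order, into consecutive blocks of sizes $d_0,\dots,d_\ell$, where
$d_j=10\cdot2^j$ for $j<\ell$. Then $10\cdot2^\ell\le d_\ell\le30\cdot2^\ell$. Let $Y_j$ be the projection
of $U$ to the $j$-th block, and $a^{(j)}$ the corresponding part of $a$. Set
$$ t_j=2n/2^j,\qquad b^{(j)}=t_j^2\,a^{(j)}. $$
Then $U\subset Y_0\times\dots\times Y_\ell$, and $Y_0\preceq E(b^{(0)})$ by a translation.
From~\eqref{eq:regular} and the ordering of $a$ we obtain, for $1\le j\le\ell$,
\begin{equation} \label{eq:blocks}
N\bigl(Y_j,E(b^{(j)})\bigr)\le e^{2^j},\qquad \max b^{(j-1)}\le4\min b^{(j)} .
\end{equation}

Starting with $f^{(0)}=b^{(0)}$, we construct non-decreasing vectors $f^{(j)}\in(0,\infty)^{d_j}$ such that
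\begin{equation} \label{eq:induction}
\Pi(f^{(j)})\le(4C_1^2)^{d_j}\,\Pi(b^{(j)}),\qquad f^{(j)}_{8\cdot2^j}\le C_1\max b^{(j)},
\end{equation}
and, for $j\ge1$,
\begin{equation} \label{eq:step}
E(f^{(j-1)})\times Y_j\preceq E(2C_1f^{(j-1)})\times E(f^{(j)}).
\end{equation}
Suppose that $f^{(j-1)}$ has been found, and put $m=2^j$. Write $f^{(j-1)}=(h,\bar h)$, where $h$ consists of
the first $8\cdot2^{j-1}=4m$ entries. By~\eqref{eq:induction} and~\eqref{eq:blocks},
$\max h\le4C_1\min b^{(j)}$. Apply Proposition~\ref{prop:compress} to $E(h)\times Y_j$ with
$\Lambda=4C_1$, and call the resulting vector $f^{(j)}$. It satisfies~\eqref{eq:induction}, because
$d_j-2m\ge8\cdot2^j$. Relation~\eqref{eq:step} follows from the inclusions
$$E(f^{(j-1)})\subset E(h)\times E(\bar h),\qquad E(C_1h)\times E(\bar h)\subset E(2C_1f^{(j-1)}).$$

Applying~\eqref{eq:step} for $j=1,\dots,\ell$ in turn, we get
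$$ U\preceq\prod_{j=0}^{\ell}E\bigl(2C_1f^{(j)}\bigr)\subset E(a'), $$
where the $j$-th block of $a'$ is $2C_1(n/d_j)f^{(j)}$. The inclusion holds since $\sum d_j/n=1$.
Using~\eqref{eq:induction} and $n/d_j\le t_j$, we find that
$$ \Pi(a')\le(8C_1^3)^n\,\Pi(a)\prod_{j=0}^{\ell}t_j^{3d_j}. $$
Finally, $10\cdot2^\ell\le n\le40\cdot2^\ell$. Thus $t_j\le80\cdot2^{\ell-j}$ and $d_j\le3n\,2^{j-\ell}$,
and
$$ \sum_{j=0}^{\ell}d_j\ln t_j\le3n\sum_{k=0}^{\infty}2^{-k}\ln(80\cdot2^k)\le Cn . $$
Hence $\Pi(a')\le C^n\Pi(a)$, as required.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
The lower bound holds because symplectomorphisms preserve volume. For the upper bound, note that a
translate of $K$ lies in the symmetric body $U=K-K$, and that $\Vol(U)\le4^{2n}\Vol(K)$ by the
Rogers--Shephard inequality~\cite{RS}. Let $\cE_0$ be the ellipsoid which Theorem~\ref{thm:Pisier}
assigns to $U$, and put $\cE=2\kappa\cE_0$. Then~\eqref{eq:regular} holds. Since
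$N(\cE_0,U)\le e^{2\kappa n}$, we also have $\Vol(\cE)\le C^n\Vol(K)$. By Theorem~\ref{thm:ellipsoid}
and Williamson's theorem, $K\preceq E(a')$ with $\Vol(E(a'))\le C^n\Vol(K)$.
Proposition~\ref{prop:wrap} now gives
$$ c^B(K)\le8\,\Pi(a')^{1/n}=8\pi\vrad^2(E(a'))\le8C\pi\vrad^2(K). $$
This completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:entropy}}]
Call a quantity {\it moderate} if it is at most $CN^{C/n}$ for some universal $C$. Sums and products of
two moderate quantities are moderate. Let $k=\lfloor n/3\rfloor$, so that $k\ge n/5$. Write the points of
$\R^{2n}$ as $(q,p,w)\in\R^k\times\R^k\times\R^{2(n-k)}$, and let $P(q,p,w)=q$. Let $x_1,\dots,x_N$ be
the centers of unit balls covering $U$.

We first place $U$ near the graph of a Lipschitz map, by the method of Johnson and
Lindenstrauss~\cite{JL}. If $u$ is uniformly distributed on $S^{2n-1}$, the density of $Pu$ is at most
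$\pi^{-k/2}\Gamma(n)/\Gamma(n-k/2)\le(n/\pi)^{k/2}$. As $\Vol(B^k)\le(2\pi e/k)^{k/2}$, the probability
that $|Pu|\le\varepsilon$ is at most $(\varepsilon\sqrt{2en/k})^k\le(6\varepsilon)^k$. Put $L=6N^{2/k}$.
There are fewer than $N^2$ pairs of distinct centers. So, after applying a suitable unitary map
(a random one works with positive probability), we may assume that
$$|x_\alpha-x_\beta|\le L\,|Px_\alpha-Px_\beta|\quad\text{for all }\alpha,\beta.$$
By Kirszbraun's theorem~\cite{Ki}, the map $Px_\alpha\mapsto x_\alpha$ has an $L$-Lipschitz extension
to $\R^k$. Mollifying it, we obtain a smooth $L$-Lipschitz map $F:\R^k\to\R^{2n}$ with
$|F(Px_\alpha)-x_\alpha|\le1$. Then $|x-F(Px)|\le R:=L+2$ for every $x\in U$. Denote the $p$- and
$w$-components of $F$ by $f$ and $g$.

Next we split off a ball. Consider the diffeomorphism
$\Psi(q,p,w)=(q,\tilde p,\tilde w)$ given by
$$ \tilde w=w-g(q),\qquad
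\tilde p_j=p_j+\omega(\partial_jg,\tilde w)+\tfrac12\,\omega(\partial_jg,g). $$
The second derivatives of $g$ cancel in the sum
$$ \sum_jdq_j\wedge d(\tilde p_j-p_j)=\sum_jdq_j\wedge\omega(\partial_jg,d\tilde w)+g^*\omega . $$
Since $w=\tilde w+g(q)$, the right-hand side equals $w^*\omega-\tilde w^*\omega$. Thus $\Psi$ is
symplectic. Define $v:\R^k\to\R^k$ by $v_j=f_j+\frac12\omega(\partial_jg,g)$. Up to the order of the
factors,
$$ \Psi(U)\subset B^{4k}(R)\times Y\times B^{2(n-3k)}(R), $$
where
$$ Y=\{(q,p) \, : \, q\in P(U),\ |p-v(q)|\le(1+L)R\}. $$
The vector field $v$ may be large, but its curl is moderate. Indeed,
$\partial_lv_j-\partial_jv_l=\partial_lf_j-\partial_jf_l+\omega(\partial_jg,\partial_lg)$, so the
operator norm of $Dv-Dv^{\top}$ is at most $2L+L^2$.

Now apply Lemma~\ref{lem:record} with $m=d=k$, $\cA=B^k$, $A=P(U)$ and $E(h)=B^{4k}(R)$. Here
$\rho=\pi R^2$ and $M$ are moderate. With $\gamma=\gamma(I)$ and $q_t=\gamma+t(q-\gamma)$, define
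$$ S(I,q)=\int_0^1\langle v(q_t),q-\gamma\rangle\,dt . $$
Differentiating under the integral sign, and using $v(q)=\int_0^1\frac{d}{dt}\bigl(t\,v(q_t)\bigr)dt$, we get
$$ v(q)-\partial_qS(I,q)=\int_0^1t\,\bigl(Dv-Dv^{\top}\bigr)(q_t)\,(q-\gamma)\,dt . $$
Apply $\Phi$, and then the maps~\eqref{eq:steer-p},~\eqref{eq:steer-q} and~\eqref{eq:action-angle}, in
this order. For a point of $B^{4k}(R)\times Y$ we have $|q-\gamma(I)|\le M$ after applying $\Phi$.
Hence its final image lies in
$$ B^{4k}\bigl(\sqrt M R\bigr)\times B^k(M)\times B^k\bigl((1+L)R+2\rho+(2L+L^2)M\bigr). $$
By Theorem~\ref{thm:extension}, the composition agrees on $B^{4k}(R)\times Y$ with a global
symplectomorphism. All the radii are moderate, and the theorem follows.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:Viterbo}}]
If $K\preceq B^{2n}(R)$, then $c(K)\le R^2c(B^{2n})$. Thus $c(K)/c(B^{2n})\le c^B(K)/\pi$, and
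Theorem~\ref{thm:main} applies. The two special cases follow from the values of $c_k^{\rm EH}$ and
$c_L$ on the ball, and from $\Vol(B^{2n})^{1/n}\asymp1/n$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:balls}}]
For $1\le p\le2$, the unit ball $K$ of $\ell_p^{2n}$ has inradius $(2n)^{1/2-1/p}$ and volume
$(2\Gamma(1+1/p))^{2n}/\Gamma(1+2n/p)$. By Stirling's formula, $\vrad(K)\asymp n^{1/2-1/p}$. The inscribed
ball gives the lower bound on $c(OK)$, and Corollary~\ref{cor:Viterbo} gives the upper bound.

For the second part, the Blaschke--Santal\'o inequality (see~\cite[Chapter~7]{Pi}) gives
$\Vol(T\times T^\circ)\le\Vol(B^n\times B^n)\le\Vol(B^{2n}(\sqrt2))$. Hence
$c(T\times T^\circ)\le2C_0\,c(B^{2n})$. By~\cite{OAI}, every ball $B^{2n}(r)$ with $\pi r^2<4$ embeds
symplectically into $T\times T^\circ$. Together with Theorem~\ref{thm:extension}, this shows that
$c(T\times T^\circ)\ge\frac4\pi\,c(B^{2n})$.
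\end{proof}

\end{document}
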